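# The semiclassical bound and the Weyl law in dimension two: necessary and sufficient conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the potentials $V\ge0$ on $\mathbb R^2$ for which $-\Delta-\alpha V$ has $O(\alpha)$ negative eigenvalues, and those for which the Weyl law holds. Both criteria involve only the integrals of $V$ over discs. The first applies to all non-atomic measures and gives the best constant in the linear bound up to an absolute factor. We prove the analogous results at the critical Sobolev exponent in every dimension. We also prove Rozenblum's conjecture that critical Birman–Schwinger operators of Ahlfors regular fractal measures are measurable in the sense of Connes, and we compute their traces.

## 1. Introduction

### 1.1. The problem and previous results

For a Radon measure $\mu\ge0$ on $\mathbb R^2$, let $N_-(\mu)$ be the maximal dimension of a subspace of $C_c^\infty(\mathbb R^2)$ on which the form $\int|\nabla u|^2dx-\int|u|^2d\mu$ is negative definite. For $\mu=V\,dx$ this is the variational definition of the number of negative eigenvalues of $-\Delta-V$.

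In dimension $d\ge3$, by the Cwikel–Lieb–Rozenblum inequality, semiclassical growth and the Weyl law are both equivalent to $V\in L^{d/2}$. The corresponding problem in the plane is to describe the potentials $V\geq 0$ for which, as $\alpha\to\infty$,

$$N_-(\alpha V)=O(\alpha),\tag{S}$$

and those for which

$$\alpha^{-1}N_-(\alpha V)\to\frac1{4\pi}\int V\,dx<\infty.\tag{W}$$

The best results known to me are the following.

- Integrability of $V$ is necessary for (S); see Grigor'yan–Netrusov–Yau [GNY]. Birman and Laptev [BL] showed that it is not sufficient, and that (S) does not imply (W).
- Solomyak [So] gave sufficient conditions combining $L\log L$ norms with a weak $\ell^1$ condition at infinity. Further sufficient conditions are due to Grigor'yan–Nadirashvili [GN] and Shargorodsky [Sh].
- The $L\log L$ estimates were extended to Ahlfors regular measures and to the critical exponent in all dimensions [KS, RS, SZ, Po].
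- Laptev and Solomyak solved both problems for radial potentials [LS1], and extended their results to potentials whose non-radial part satisfies a mixed-norm condition [LS2]. They state the general problem as open.

A second problem concerns fractals. Rozenblum [Ro] proved Connes measurability of critical Birman–Schwinger operators for measures on Lipschitz surfaces and on a class of rectifiable sets. He conjectured it for Ahlfors regular measures of fractional dimension, noting that there were "no visible approaches to this problem" [Ro, §1.5].

### 1.2. The lacunary counting function

Let $X$ be a closed connected Riemannian manifold of dimension $d\ge1$ and diameter $D$. Let $\mu$ be a non-atomic Borel measure on $X$ of mass $M\in(0,\infty)$. For $k\ge0$ put

$$m_k=2^{-k}M,\qquad r_k(x)=\sup\{r\le D:\mu(B(x,r))\le m_k\},\qquad \ell_k(x)=\log\frac{r_k(x)}{r_{k+1}(x)},$$

where $B(x,r)$ is the open ball. Thus $\ell_k(x)$ is the logarithmic width of the annulus around $x$ across which the mass doubles from $m_{k+1}$ to $m_k$. When $\ell_k(x)>1$ we regard this annulus as a *lacuna* of weight $m_k\ell_k(x)$. Define

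$$\Lambda_\mu(t)=\sum_{k\ge0}\frac1{m_k}\,\mu\{x:\ \ell_k(x)>1,\ m_k\ell_k(x)>t\},\qquad \|\mu\|_*=M+\sup_{t>0}t\Lambda_\mu(t).$$

Roughly, $\Lambda_\mu(t)$ counts the distinct lacunae of weight greater than $t$.

For a finite measure on $\mathbb R^2$, we compute these quantities on the unit sphere, using any conformal identification $\mathbb R^2\cup\{\infty\}\cong S^2$. The identification is *balanced* if $\int_{S^2}x\,d\mu=0$. Every finite non-atomic measure admits a balanced identification [He, DE].

### 1.3. New results

**Theorem 1.** Let $\mu\ne0$ be a non-atomic Radon measure on $\mathbb R^2$.

(a) $N_-(\alpha\mu)=O(\alpha)$ as $\alpha\to\infty$ if and only if $\mu$ is finite and $\Lambda_\mu(t)=O(1/t)$ as $t\to0$.

(b) If $\mu=V\,dx$, then (W) holds if and only if $V\in L^1$ and $\Lambda_\mu(t)=o(1/t)$ as $t\to0$.

(c) If $\mu$ is finite and the identification is balanced, then, with absolute constants $c,C>0$,

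$$c\|\mu\|_*\le\sup_{\alpha>0}\frac{N_-(\alpha\mu)-1}{\alpha}\le C\|\mu\|_*.$$

The upper bound holds for every identification.

By (c), the inequality $N_-(\mu)\le1+C\|\mu\|_*$ implies, up to an absolute factor, every valid bound $N_-(\mu)\le1+F(\mu)$ with $F$ homogeneous of degree one. Summing a geometric series for each $x$ gives

$$t\Lambda_\mu(t)\le2\int\sup_k\ell_k\,d\mu.\tag{1}$$

Hence a simple consequence is $N_-(\mu)\le1+C\int(1+\sup_k\ell_k)\,d\mu$.

Theorem 1 follows from a result in all dimensions. Let $H=H^{d/2}(X)$, with norm $\|(1-\Delta)^{d/4}u\|_2$. Let $n_\mu(t)$ be the maximal dimension of a subspace of $C^\infty(X)$ on which $\int|u|^2d\mu-t\|u\|_H^2$ is positive definite. If the form $\int|u|^2d\mu$ is bounded on $H$, denote its operator by $T_\mu$. Put $c_d=(2\pi)^{-d}|S^{d-1}|$.

**Theorem 2.** (a) The following are equivalent: $n_\mu(t)=O(1/t)$ as $t\to0$; $\Lambda_\mu(t)=O(1/t)$ as $t\to0$; $\|\mu\|_*<\infty$. In this case $T_\mu$ is compact, and, with constants depending only on $X$,

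$$c\|\mu\|_*\le\sup_{t>0}t\,n_\mu(t)\le C\|\mu\|_*,\qquad \limsup_{t\to0}t\,n_\mu(t)\ge \frac{c_dM}{d}.$$

(b) If $\mu$ is absolutely continuous, then $t\,n_\mu(t)\to c_dM/d$ as $t\to0$ if and only if $t\Lambda_\mu(t)\to0$.

For a compact operator $T\ge0$, write $\lambda_1(T)\ge\lambda_2(T)\ge\cdots$ for its eigenvalues and $S_n(T)=\sum_{j\le n}\lambda_j(T)$. The ideal $\mathcal L_{1,\infty}$ consists of the operators with singular values $O(1/n)$. A trace on it is *normalized* if it equals $1$ on $\operatorname{diag}(1/n)$. Define

$$E_n(\mu)=\sup\sum_{i=1}^n\mu(A_i)\log\frac{D}{\operatorname{diam}A_i},$$

where the supremum is over disjoint Borel sets and null sets contribute zero. For a classical pseudodifferential operator $P$ of order $-d$ with principal symbol $p_{-d}$, put

$$c_P(x)=(2\pi)^{-d}\int_{|\xi|=1}p_{-d}(x,\xi)\,d\xi.$$

Let $P_\mu$ be the operator $f\mapsto P(f\mu)$ on $L^2(\mu)$.

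**Theorem 3.** (a) If $\|\mu\|_*<\infty$ and $P\ge0$, then $P_\mu\in\mathcal L_{1,\infty}$ and

$$S_n(P_\mu)=E_n(c_P\mu)+O(1).$$

(b) Let $0<s\le d$, and suppose $\nu(B(x,r))\asymp r^s$ for $x\in\operatorname{supp}\nu$ and $0<r\le D$. Let $V\in L\log L(\nu)$ be real. Let $\mathfrak A$ be classical of order $-d/2$, with principal symbol $a$. Then the operator $T$ on $L^2(X)$ with form $\int|\mathfrak Au|^2V\,d\nu$ satisfies

$$\varphi(T)=\frac1{s(2\pi)^d}\int_X\int_{|\xi|=1}|a(x,\xi)|^2\,d\xi\;V(x)\,d\nu(x)$$

for every normalized trace $\varphi$ on $\mathcal L_{1,\infty}$, continuous or not.

Part (b) proves Rozenblum's conjecture. It covers compactly supported measures in $\mathbb R^d$ as well. Indeed, for $V\geq0$ the nonzero eigenvalues depend only on the kernel of $\mathfrak A\mathfrak A^*$ near the support, which can be cut off and moved to a torus.

### 1.4. Origin of the method

The starting point is the work of Guido and Isola [GI]. Following Connes, they attach to a fractal a direct sum of elementary blocks, one for each lacuna or filled cell, whose eigenvalues are explicit. They read traces from partial sums $S_n$ in ranges where replacing $n$ by a fixed multiple makes no difference.

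We apply this scheme to an arbitrary measure, with lacunae taken in the logarithm of the scale. Our operator is a sum of overlapping blocks, and Lemma 5 shows that it obeys the estimates of the direct sum. Comparing partial sums at proportional indices then gives the necessity of the Weyl criterion and the trace formula.

We also use piecewise approximation in the manner of Birman–Solomyak [BS], the familiar one-third trick, random dyadic grids [NTV], and annular test functions as in [GNY].

## 2. Preliminaries

Until Section 7, constants depend only on $X$. Write $\Lambda=\Lambda_\mu$, and let $n(t,T)$ be the number of eigenvalues of $T$ exceeding $t$. When $T_\mu$ is compact, $n_\mu(t)=n(t,T_\mu)$.

### Standard facts

**(F1)** For positive compact $A,B$ and $0<p\le1$, the inequalities of Weyl, Rotfel'd and Ky Fan give

$$n(t+t',A+B)\le n(t,A)+n(t',B),\qquad \operatorname{Tr}(A+B)^p\le\operatorname{Tr}A^p+\operatorname{Tr}B^p,$$

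$$S_n(A+B)\le S_n(A)+S_n(B),\qquad S_n(A)+S_m(B)\le S_{n+m}(A+B).$$

Consequently, for positive $A,B\in\mathcal L_{1,\infty}$ and a fixed integer $q\geq1$,

$$S_{qn}(A)=S_n(A)+O(1),\qquad S_n(A+B)=S_n(A)+S_n(B)+O(1).\tag{2}$$

**(F2)** If $\mu$ has bounded density, then $t\,n_\mu(t)\to c_dM/d$ as $t\to0$. This is the Birman–Solomyak Weyl law [BS]; see [Po] for closed manifolds.

**(F3)** A classical operator $P$ of order $-d$ has kernel $c_P(x)\log(D/\operatorname{dist}(x,y))+O(1)$ [GVF, Ch. 7].

Suppose the restriction map $\gamma:H\to L^2(\mu)$ is bounded. Then $\mu\in H^{-d/2}$ has finite logarithmic energy, and mollification shows that $P_\mu$ is given by this kernel on bounded functions. We have $T_\mu=\gamma^*\gamma$. For $P=(1-\Delta)^{-d/2}$ we have $P_\mu=\gamma\gamma^*$ and $c_P=c_d$. For general $P\geq0$, we have $0\le P_\mu\le C_P\gamma\gamma^*$.

**(F4)** If $0\le T\in\mathcal L_{1,\infty}$ and $S_n(T)=b\log n+O(1)$, then every normalized trace equals $b$ on $T$ [LSZ, §10.1].

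### Two observations

Suppose a compact operator $K\ge0$ on $L^2(\mu)$ has kernel $g(x)\log(D/\operatorname{dist}(x,y))+O(1)$, with $g\ge0$ bounded. Testing on the orthonormal functions $\mu(A_i)^{-1/2}1_{A_i}$ gives

$$S_n(K)\ge E_n(g\mu)-O(1).\tag{3}$$

Next, the functions $r_k$ are positive and $1$-Lipschitz. They satisfy

$$\mu(B(x,r_k(x)))\le m_k\le\mu(\overline B(x,r_k(x))),\tag{4}$$

and $\mu(B(x,r))>m_k$ whenever $k\ge1$ and $r>r_k(x)$. We claim that

$$\Lambda(t)=O(1/t)\text{ as }t\to0\quad\Longrightarrow\quad\|\mu\|_*<\infty.\tag{5}$$

Suppose $m_k\ell_k(x)>4M$, so that $\ell_k(x)>4$. On $\overline B(x,r_{k+1}(x))$, the Lipschitz property gives $\ell_k\ge\ell_k(x)-\log4\ge\ell_k(x)/2$. By (4), level $k$ then contributes at least $1/2$ to the finite sum $\Lambda(2M)$. So there are only finitely many such $k$. Since each $\ell_k$ is continuous, $\Lambda(t)$ vanishes for large $t$. As $\Lambda$ is nonincreasing, (5) follows.

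## 3. The upper bound

### 3.1. A model kernel

Split $X$ into finitely many disjoint Borel sets $Y$, each lying in the cube $[0,1]^d$ of a chart that contains $[-2,3]^d$. On the larger cube, Euclidean and Riemannian distances are comparable. Fix one $Y$, and a measure $\sigma\le\mu$ carried by $Y$.

Choose a radial $0\le\phi\in C_c^\infty(\{|x|<1/6\})$ with $\int\phi^2=\log2$. Put

$$\phi_{j,z}(x)=2^{jd/2}\phi(2^j(x-z)),\qquad G_j(x,y)=\int\phi_{j,z}(x)\phi_{j,z}(y)\,dz,\qquad G=\sum_{j\ge0}G_j.$$

Then $G_j(x,y)=\log 2+O(2^j|x-y|)$, and $G_j$ vanishes when $2^j|x-y|\geq1$. Hence

$$G(x,y)=\log\frac{D}{\operatorname{dist}(x,y)}+O(1)\quad\text{on }Y\times Y.\tag{6}$$

As a convolution kernel, $G$ has Fourier transform

$$\sum_j2^{-jd}|\hat\phi(2^{-j}\xi)|^2\ge c(1+|\xi|)^{-d},$$

because $\hat\phi(0)\neq0$. We also write $G$ for the integral operator on $L^2(\sigma)$. A cutoff and Cauchy–Schwarz give

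$$\Big|\int u\bar f\,d\sigma\Big|^2\le C\|u\|_H^2\langle Gf,f\rangle.$$

So if $G$ is bounded, the restriction map $\gamma:H\to L^2(\sigma)$ is bounded and

$$\gamma\gamma^*\le CG.\tag{7}$$

### 3.2. Chains

Fix $\omega\in[0,1)^d$. Consider the $2^d$ grids obtained by translating the half-open dyadic cubes by $\omega+v$, where $v\in\{0,1/3\}^d$. We use cubes of side $l(Q)=2^{-j}$ and generation $j\ge0$.

The lattices $2^{-j}\mathbb Z$ and $1/3+2^{-j}\mathbb Z$ are at distance $2^{-j}/3$. So $\operatorname{supp}\phi_{j,z}$ lies in a generation $j$ cube of at least one grid. Assign $(j,z)$ to the first such cube $Q$, and let $\Omega_Q$ be the set of $z$ assigned to $Q$. Then

$$G=\sum_QG_Q,\qquad G_Q(x,y)=\langle F_Q(x),F_Q(y)\rangle,\qquad F_Q(x)=\big(z\mapsto\phi_{j,z}(x)\big)\in L^2(\Omega_Q).$$

The map $F_Q$ vanishes off $Q$, has norm at most $1$, and has Lipschitz constant at most $C/l(Q)$.

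Discard the cubes that miss $Y$ or have $\mu(Q)=0$, since they contribute nothing on $L^2(\sigma)$. A remaining cube has *level* $k$ if $m_{k+1}<\mu(Q)\le m_k$. Levels are defined using $\mu$, not $\sigma$.

A level $k$ cube cannot contain two disjoint level $k$ cubes. Thus, in each grid, the level $k$ cubes inside a maximal one form a *chain*

$$\kappa:\quad Q_1\supset Q_2\supset\dots\supset Q_{|\kappa|}$$

of consecutive generations. It is finite because $\mu$ has no atoms. Put

$$Q_\kappa=Q_1,\qquad w_\kappa=m_k|\kappa|,\qquad G_\kappa=\sum_{Q\in\kappa}G_Q.$$

In one grid, the cubes $Q_\kappa$ of level $k$ are disjoint, and there are at most $2^{k+1}$ of them.

Fix $p=(d+2)/(d+3)$ and $\psi(\tau)=\min(\tau^p,\tau^2)$.

**Lemma 4.** $\operatorname{Tr}G_\kappa^p\le C\big(|\kappa|\,\sigma(Q_\kappa)\big)^p$.

*Proof.* Write $h=|\kappa|$ and $F=(F_{Q_i})_{i\le h}$. Consider the rings $R_i=Q_i\setminus Q_{i+1}$, where $Q_{h+1}=\emptyset$. If $x\in R_i$, $y\in R_{i'}$ and $i\le i'$, then

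$$\|F(x)-F(y)\|^2\le C\frac{|x-y|^2}{l(Q_i)^2}+(i'-i).$$

Here we used the Lipschitz bound for the first $i$ components and the norm bound for the next $i'-i$. The remaining components vanish.

For each integer $q\ge1$, we can therefore partition $Q_\kappa$ into at most $q^{d+1}$ sets on each of which $\|F(x)-F(y)\|^2\le Ch/q$. If $q\le h$, group the rings into blocks of at most $\lceil h/q\rceil$ consecutive ones. If $q>h$, cut each ring $R_i$ by dividing $Q_i$ into $q^d$ equal cubes.

Let $\Pi$ be the orthogonal projection in $L^2(\sigma)$ onto the span of the indicators of these sets. Then

$$\sum_{n>q^{d+1}}\lambda_n(G_\kappa)\le\operatorname{Tr}\big((1-\Pi)G_\kappa\big)=\int\|F-\Pi F\|^2d\sigma\le \frac{Ch\,\sigma(Q_\kappa)}q.$$

Also $\operatorname{Tr}G_\kappa\le h\sigma(Q_\kappa)$. Hence $\lambda_n(G_\kappa)\le Ch\sigma(Q_\kappa)\,n^{-(d+2)/(d+1)}$. The $p$-th powers are summable because $p>(d+1)/(d+2)$. ∎

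**Lemma 5.** For a set $\mathcal C$ of chains, let $G_{\mathcal C}=\sum_{\kappa\in\mathcal C}G_\kappa$. Then

$$\operatorname{Tr}G_{\mathcal C}^p\le C\sum_{\mathcal C}w_\kappa^p,\qquad \operatorname{Tr}G_{\mathcal C}^2\le C\sum_{\mathcal C}w_\kappa^2.$$

If $\sum_{\mathcal C}\psi(w_\kappa/t)<\infty$, then $G_{\mathcal C}$ is compact and $n(2t,G_{\mathcal C})\le C\sum_{\mathcal C}\psi(w_\kappa/t)$.

*Proof.* The first bound follows from Lemma 4 and (F1).

For the second, the triangle inequality reduces us to one grid. Put $h_k(x)=|\kappa|$ if $x\in Q_\kappa$ for a level $k$ chain $\kappa\in\mathcal C$, and $h_k(x)=0$ otherwise. Since $0\le G_\kappa(x,y)\le|\kappa|1_{Q_\kappa}(x)1_{Q_\kappa}(y)$,

$$\int G_{\mathcal C}(x,y)^2d\mu(y)\le\sum_{k,k'}h_k(x)h_{k'}(x)\min(m_k,m_{k'})\le C\sum_kh_k(x)^2m_k.$$

The last step uses $\min(m_k,m_{k'})=2^{-|k-k'|/2}\sqrt{m_km_{k'}}$. Now integrate in $x$ and use $\sigma\le\mu$.

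For the final assertion, apply the first bound to the chains with $w_\kappa>t$ and the second to the others. ∎

### 3.3. From chains to lacunae

**Lemma 6.** There is a bounded function $\eta$, depending only on $X$, such that $\eta(L)\to0$ as $L\to\infty$ and the following holds. For all $L\ge0$ and $t>0$, some $\omega$ satisfies

$$\sum_{|\kappa|>L}\psi(w_\kappa/t)\le C\int_0^\infty\Lambda(t\tau)\psi'(\tau)\,d\tau+\eta(L)\frac Mt.$$

*Proof.* Choose $\omega$ uniformly at random, and consider one of the grids. Let $\kappa$ have level $k$, and let $x$ belong to its smallest cube.

Each $Q\in\kappa$ contains $x$ and has mass greater than $m_{k+1}$, so $l(Q)\ge c\,r_{k+1}(x)$. Fix a large constant $C_1$. At most $C_2(1+\ell_k(x))$ cubes of $\kappa$ have $l(Q)\le C_1r_k(x)$, where we take $C_2\geq1$.

Suppose instead that $l(Q)>C_1r_k(x)$. Then $r_k(x)<1/C_1$, so $k\ge1$ and $B(x,2r_k(x))$ lies in $[-2,3]^d$. This ball has mass greater than $m_k$, so it is not contained in $Q$. Hence $x$ is within Euclidean distance $C_3r_k(x)$ of $\partial Q$.

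For $x\in[-1,2]^d$, let $\zeta_k(x)$ count the generations $j\geq0$ such that $2^{-j}>C_1r_k(x)$ and $x$ is within $C_3r_k(x)$ of the boundary of its generation $j$ cube. Set $\zeta_k=0$ elsewhere. A given $j$ is counted with probability at most $C2^jr_k(x)$. If $\zeta_k(x)\ge h\geq1$, some counted $j$ has $2^jr_k(x)\le C2^{-h}$. A union bound gives

$$\mathbb P(\zeta_k(x)\ge h)\le C2^{-h}.$$

We have shown that, on the smallest cube of $\kappa$,

$$|\kappa|\le b_k(x):=C_2(1+\ell_k(x))+\zeta_k(x).$$

At level $k$ these smallest cubes are disjoint and have mass greater than $m_k/2$. Therefore

$$\sum_{|\kappa|>L}\psi(w_\kappa/t)\le\sum_k\frac2{m_k}\int\psi(m_kb_k/t)\,1_{\{b_k>L\}}\,d\mu.$$

We take expectations, using $\psi(b\tau)\le b^2\psi(\tau)$ for $b\ge1$.

Where $\ell_k>1$, we have $b_k\le(2C_2+\zeta_k)\ell_k$. The expected integrand is at most $C\psi(m_k\ell_k/t)$. The layer-cake formula gives the first term in the lemma.

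Where $\ell_k\le1$, the expected integrand is at most

$$\psi(m_k/t)\,\mathbb E\big[(2C_2+\zeta_k)^2\,1_{\{2C_2+\zeta_k>L\}}\big].$$

This expectation is bounded and tends to zero as $L\to\infty$, uniformly in $x$, $k$ and $\mu$. Since $\sum_k2^k\psi(m_k/t)\le CM/t$, this gives the second term.

Sum over the grids and choose $\omega$ for which the total is at most its expectation. ∎

Note that $\int_0^\infty\psi'(\tau)\,d\tau/\tau<\infty$. Taking $L=0$, for every $t>0$ we obtain an $\omega$ with

$$\sum_\kappa\psi(w_\kappa/t)\le C\|\mu\|_*/t.\tag{8}$$

For a measure $\sigma$, write $\beta(\sigma)=\limsup_{t\to0}t\,n_\sigma(t)$.

**Proposition 7.** (a) If $\|\mu\|_*<\infty$, then each local operator $G$ lies in $\mathcal L_{1,\infty}$, the operator $T_\mu$ is compact, and $n_\mu(t)\le C\|\mu\|_*/t$.

(b) If also $t\Lambda(t)\to0$ as $t\to0$, then $\beta(\sigma)\to0$ as $\sigma(X)\to0$ through measures $0\le\sigma\le\mu$.

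*Proof.* Part (a) follows from (8), Lemma 5 and (7), after summing over the sets $Y$ by (F1).

For (b), we may again assume that $\sigma$ is carried by one $Y$. Put $\delta=\sigma(X)/M$, fix $L\ge1$, and for each $t$ choose $\omega$ by Lemma 6. Let $G_{\rm long}$ be the sum over the chains with $|\kappa|>L$. Lemma 5 and dominated convergence give

$$t\,n(2t,G_{\rm long})\le o(1)+C\eta(L)M\qquad(t\to0).$$

Let $G^{(k)}$ be the sum over the remaining chains of level $k$. There are at most $C2^k$ of them, and $\sum\sigma(Q_\kappa)\le C\delta M$. Lemma 4 with Hölder's inequality gives the first bound below, and the pointwise bound on $G_\kappa$ gives the second:

$$\operatorname{Tr}(G^{(k)})^p\le CL^p2^{k(1-p)}(\delta M)^p,\qquad \|G^{(k)}\|_{HS}^2\le CL^2m_k\delta M.$$

Sum the first bound over $m_k>t$. Sum the Hilbert–Schmidt norms over $m_k\le t$. This gives, uniformly in $\omega$,

$$t\,n\Big(2t,\sum_kG^{(k)}\Big)\le CM(L^p\delta^p+L^2\delta).$$

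By (7), $\beta(\sigma)\le CM(\eta(L)+L^2\delta^p)$. Let $\delta\to0$ and then $L\to\infty$. ∎

## 4. The lower bound

For $L\ge1$ and $t>0$ put

$$Z_k=\{x:\ell_k(x)>\max(L,t/m_k)\},\qquad \Lambda^L(t)=\sum_km_k^{-1}\mu(Z_k).$$

Thus $\Lambda^1=\Lambda$.

**Proposition 8.** Suppose $\mu=\mu_1+\sigma$, where $\sigma\ge0$ and $0\le\mu_1\le R\,\mathrm{vol}$ for some $R\ge0$. Then

$$\Lambda^L(t)\le Cn_\sigma(ct)+CRe^{-3L/8}/t.$$

In particular, $\Lambda(t)\le Cn_\mu(ct)$.

*Proof.* **Covering.** For each $k$, choose a maximal family of disjoint balls $B(x_i,r_k(x_i)/5)$, $i\in I_k$, with centres in $Z_k$. It is finite because $\min r_k>0$. Since $r_k$ is $1$-Lipschitz, the balls $B_i=B(x_i,r_k(x_i)/2)$ cover $Z_k$. By (4),

$$|I_k|\ge\mu(Z_k)/m_k.$$

If $y\in B_i$, then $\frac23r_k(y)\le r_k(x_i)\le2r_k(y)$. Comparing volumes of the disjoint balls gives

$$\sum_{i\in I_k}1_{B_i}\le C,\qquad \sum_{i\in I_k}r_k(x_i)^d\le C.\tag{9}$$

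**Test functions.** Fix $i\in I_k$. Write $\ell=\ell_k(x_i)>1$, $h=\lfloor\ell\rfloor$, and $\rho_j=e^{j/4}r_{k+1}(x_i)$. Then

$$\rho_h\le e^{-3\ell/4}r_k(x_i)<r_k(x_i)/2.$$

For $1\le j\le h$, choose a smooth function $0\le\chi_j\le1$ that equals $1$ on $\overline B(x_i,\rho_{j-1})$, vanishes off $B(x_i,\rho_j)$, and satisfies $|\nabla^b\chi_j|\le C\rho_j^{-b}$ for $b\le d$. For $j\le j'$,

$$|\langle\chi_j,\chi_{j'}\rangle_H|\le\|\chi_j\|_{L^2}\|\chi_{j'}\|_{H^d}\le C(\rho_j/\rho_{j'})^{d/2}.$$

Put $f_i=m_k^{-1/2}h^{-1}\sum_j\chi_j$. Using (4), we get

$$\tfrac12\le\int f_i^2\,d\mu\le1,\qquad \|f_i\|_H^2\le\frac C{m_k\ell}\le\frac Ct.\tag{10}$$

**Gram matrices.** Fix $K$, and let $I$ be the disjoint union of the $I_k$ with $k\le K$. Let $\Gamma$, $\Gamma_1$, $\Gamma_\sigma$ and $\Gamma_H$ be the Gram matrices of $(f_i)_{i\in I}$ in $L^2(\mu)$, $L^2(\mu_1)$, $L^2(\sigma)$ and $H$.

The entries of $\Gamma$ are nonnegative. For $i\in I_k$ and $k'\le k$, (9) gives

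$$\sum_{i'\in I_{k'}}\Gamma_{ii'}\le \frac{C\mu(B_i)}{\sqrt{m_km_{k'}}}\le C2^{-(k-k')/2}.$$

By symmetry, $\operatorname{Tr}\Gamma^2\le C|I|$. By (10), $\operatorname{Tr}\Gamma\ge|I|/2$, so the eigenvalues exceeding $1/4$ have sum at least $|I|/4$. Cauchy–Schwarz now yields

$$n(1/4,\Gamma)\ge c_1|I|.$$

The bound on $\rho_h$ and (9) give

$$\operatorname{Tr}\Gamma_1\le CR\sum_km_k^{-1}e^{-\frac34\max(L,\,t/m_k)}\le CRe^{-3L/8}\sum_km_k^{-1}e^{-3t/(8m_k)}\le \frac{CRe^{-3L/8}}t.$$

Since $\Gamma=\Gamma_1+\Gamma_\sigma$, we have $n(1/8,\Gamma_\sigma)\ge c_1|I|-8\operatorname{Tr}\Gamma_1$. Also $\operatorname{Tr}\Gamma_H\le C|I|/t$, so $n(C'/t,\Gamma_H)\le c_1|I|/2$ for a suitable $C'$.

Intersect the spectral subspace $\{\Gamma_\sigma>1/8\}$ with the spectral subspace $\{\Gamma_H\le C'/t\}$. The intersection has dimension at least $c_1|I|/2-8\operatorname{Tr}\Gamma_1$. For a nonzero vector $v$ in it, the function $u=\sum v_if_i$ satisfies

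$$\int|u|^2d\sigma>\frac{|v|^2}8\ge\frac t{8C'}\|u\|_H^2.$$

In particular $u\ne0$. Hence $n_\sigma(t/(8C'))\ge c_1|I|/2-8\operatorname{Tr}\Gamma_1$. Let $K\to\infty$. ∎

## 5. Proof of Theorem 2

**Part (a).** The equivalences, compactness and the upper bound follow from (5) and Propositions 7(a) and 8.

Partitioning $X$ into $n$ sets of diameter at most $Cn^{-1/d}$ gives $E_n(\mu)\ge (M/d)\log n-CM$. By (F3) and (3),

$$S_n(T_\mu)\ge (c_dM/d)\log n-O(1).$$

Therefore $\beta(\mu)=\limsup_nn\lambda_n(T_\mu)\ge c_dM/d$. Together with Proposition 8, this gives $\|\mu\|_*\le C\sup_t t\,n_\mu(t)$.

**Part (b), sufficiency.** Write $\mu=V\,\mathrm{vol}$, $\mu_R=\min(V,R)\,\mathrm{vol}$, and $\sigma_R=\mu-\mu_R$. If $t\Lambda(t)\to0$, then (5) and Proposition 7(b) give $\beta(\sigma_R)\to0$ as $R\to\infty$. For $0<\varepsilon<1$,

$$n_{\mu_R}(t)\le n_\mu(t)\le n_{\mu_R}((1-\varepsilon)t)+n_{\sigma_R}(\varepsilon t).$$

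Multiply by $t$ and apply (F2). Letting $t\to0$, then $R\to\infty$, then $\varepsilon\to0$ proves the Weyl law.

**Part (b), necessity.** We use a comparison of partial sums.

**Lemma 9.** Let $A,B\ge0$ be compact, with $n\lambda_n(A)\to a$ and $n\lambda_n(A+B)\to a+\delta$. Then for every integer $q\ge2$,

$$\limsup_nn\lambda_n(B)\le2\delta\log(q+2)+4a/q.$$

*Proof.* Put $b=\lambda_{2n}(B)$, and choose a rank $2n$ projection $\Pi$ with $b\Pi\le B$. By (F1),

$$S_{qn}(A)+2nb\le S_{(q+2)n}(A+b\Pi),\qquad S_n(A+b\Pi)\le S_n(A)+nb.$$

Combining these inequalities and using $A+b\Pi\le A+B$, we get

$$nb\le\sum_{j=n+1}^{(q+2)n}\lambda_j(A+B)-\sum_{j=n+1}^{qn}\lambda_j(A).$$

The right side tends to $(a+\delta)\log(q+2)-a\log q$, which is at most $\delta\log(q+2)+2a/q$. ∎

Assume the Weyl law for $\mu$. By part (a), $T_\mu$ is compact. Apply Lemma 9 to $A=T_{\mu_R}$ and $B=T_{\sigma_R}$. By (F2), $a\le c_dM/d$ and $\delta=c_d\sigma_R(X)/d$. Letting $R\to\infty$ and then $q\to\infty$ shows that $\beta(\sigma_R)\to0$.

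At every Lebesgue point with $0<V(x)<\infty$, we have $\ell_k(x)\to(\log2)/d<1$. Hence $\mu\{\ell_k>1\}\to0$. For fixed $L$, it follows that

$$\Lambda(t)\le\Lambda^L(t)+\sum_{k:\,m_k>t/L}\frac{\mu\{\ell_k>1\}}{m_k}=\Lambda^L(t)+o(1/t).$$

Proposition 8 now gives

$$\limsup_{t\to0}t\Lambda(t)\le C\beta(\sigma_R)+CRe^{-3L/8}.$$

Let $L\to\infty$ and then $R\to\infty$. ∎

## 6. Proof of Theorem 1

First let $\mu$ be finite, and transfer it to $S^2$. The Dirichlet integral is conformally invariant. There are smooth cutoffs $0\le\chi_j\le1$ that vanish near $\infty$, tend to $1$ on $\mathbb R^2$, and satisfy $\int|\nabla\chi_j|^2\to0$. Multiplying a finite-dimensional test space by $\chi_j$ shows that $N_-$ may equally be computed on $C^\infty(S^2)$.

On the orthogonal complement of a finite number $J_\varepsilon$ of spherical harmonics, $\int|\nabla u|^2\ge(1-\varepsilon)\|u\|_H^2$. The first nonzero eigenvalue of the sphere is $2$, so we may take $J_{1/3}=1$. Therefore

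$$n_\mu(1/\alpha)\le N_-(\alpha\mu)\le J_\varepsilon+n_\mu((1-\varepsilon)/\alpha).\tag{11}$$

Thus $N_-(\alpha\mu)/\alpha$ as $\alpha\to\infty$ and $t\,n_\mu(t)$ as $t\to0$ have the same upper and lower limits. Since $c_2/2=1/(4\pi)$, Theorem 2 gives (a) and (b) for finite measures, and the upper bound in (c).

Now let $\mu$ be any non-atomic Radon measure with $N_-(\alpha\mu)=O(\alpha)$. Applying Theorem 2(a) and (11) to its restriction to a disc $B$ gives

$$\mu(B)\le4\pi\limsup_{\alpha\to\infty}N_-(\alpha\mu)/\alpha.$$

So $\mu$ is finite. This completes (a) and (b).

For the lower bound in (c), let $\Theta$ be the supremum there, and assume it is finite. By (11), $n_\mu(t)\le1+\Theta/t$. So $T_\mu$ is compact, and

$$\sup_tt\,n_\mu(t)\le\lambda+\Theta,\qquad\text{where }\lambda=\lambda_1(T_\mu).$$

By Theorem 2(a), it remains to prove $\lambda\le C\Theta$.

Localize an almost maximizing function by a fixed smooth partition of unity. This gives a smooth $u$, supported in a cap $\{x\cdot e\ge1/2\}$ with $e\in S^2$, such that $\int|u|^2d\mu>c\lambda\|u\|_H^2$. Since the identification is balanced, the cap has mass at most $2M/3$. For every constant $b$, Cauchy–Schwarz gives

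$$\int|u-b|^2d\mu\ge\int|u|^2d\mu-\frac1M\Big|\int u\,d\mu\Big|^2\ge\frac13\int|u|^2d\mu.$$

Testing on $\operatorname{span}\{1,u\}$ shows that $N_-(\alpha\mu)\ge2$ for $\alpha=3/(c\lambda)$. Hence $\Theta\ge c\lambda/3$. ∎

## 7. Proof of Theorem 3

Constants may now depend on the measures and operators, but not on $n$.

### Part (a)

By (F3) and Theorem 2, $P_\mu\in\mathcal L_{1,\infty}$. The lower bound for $S_n(P_\mu)$ is (3). We prove the upper bound in three steps.

**Step 1: the model kernel.** Let $\sigma=\mu|_Y$. We claim that

$$S_n(G)\le E_n(\sigma)+O(1).\tag{12}$$

By (8), choose $\omega$ with $\sum_\kappa\psi(nw_\kappa)\le Cn$. Let $\mathcal C$ be the finite set of chains with $w_\kappa>1/n$. Lemma 5 gives

$$S_n(G)\le\operatorname{Tr}G_{\mathcal C}+\sqrt n\,\|G-G_{\mathcal C}\|_{HS}\le\operatorname{Tr}G_{\mathcal C}+C.$$

Let $j(x)$ be the largest generation of a cube that contains $x$ and belongs to a chain in $\mathcal C$. Put $j(x)=-1$ if there is none. All cubes of one generation together contribute at most $\log2$ to the diagonal of the kernel. So

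$$\operatorname{Tr}G_{\mathcal C}\le\log2\int(j(x)+1)\,d\sigma.$$

For $\kappa\in\mathcal C$ put $q_\kappa=\lceil(nw_\kappa)^p\rceil$. Mark the largest cube of $\kappa$ and every $\lceil|\kappa|/q_\kappa\rceil$-th cube after it. At most $\sum q_\kappa\le C_0n$ cubes are marked, for a fixed integer $C_0$.

Define $j'(x)$ like $j(x)$, using only marked cubes. Every cube of $\kappa$ lies at most $|\kappa|/q_\kappa$ generations below a marked one. Since $1-p\le p$,

$$\int(j-j')\,d\sigma\le\sum_{\mathcal C}\frac{w_\kappa}{q_\kappa}\le\frac1n\sum_{\mathcal C}(nw_\kappa)^{1-p}\le C.$$

Assign each $x\in Y$ with $j'(x)\ge0$ to the first marked cube of generation $j'(x)$ containing it. This gives at most $C_0n$ disjoint Borel sets, and the set containing $x$ has diameter at most $C2^{-j'(x)}$. Hence $S_n(G)\le E_{C_0n}(\sigma)+C$. Apply this with $\lfloor n/C_0\rfloor$ in place of $n$ and use (2) to obtain (12).

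**Step 2: general $P$ on one chart.** By (F3) and (7), there is a constant $b\ge\max c_P$ with $P_\sigma\le bG$. By (6), the lower bound (3) applies to the positive operator $bG-P_\sigma$, with $g=b-c_P$. Using (2) and (12),

$$\begin{aligned}S_n(P_\sigma)&=S_n(bG)-S_n(bG-P_\sigma)+O(1)\\&\le E_n(b\sigma)-E_n((b-c_P)\sigma)+O(1)\\&\le E_n(c_P\sigma)+O(1).\end{aligned}$$

The last inequality holds because $E_n$ is a supremum of linear functionals of the measure, and hence subadditive.

**Step 3: summing over charts.** Let $Y_1,\dots,Y_J$ be the partition of $X$ from §3.1. Write $P_\mu=\sum_iP_\mu^{1/2}1_{Y_i}P_\mu^{1/2}$. The $i$-th summand has the same nonzero eigenvalues as $P_{\mu|_{Y_i}}$. Thus

$$S_n(P_\mu)\le\sum_iE_n(c_P\mu|_{Y_i})+O(1)\le E_{Jn}(c_P\mu)+O(1).$$

Another application of (2) proves (a).

### Part (b)

By linearity, assume $V\ge0$ and $\mu=V\nu\neq0$.

We first check that $\|\mu\|_*<\infty$. This recovers the weak trace class membership proved in [RS]. On $\operatorname{supp}\nu$ put

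$$\theta^+(x)=\sup_{0<r\le D}\frac{\mu(\overline B(x,r))}{r^s},\qquad \theta^-(x)=\inf_{0<r\le D}\frac{\mu(B(x,r))}{r^s}.$$

By (4), $s\ell_k\le\log(2\theta^+/\theta^-)$ for every $k$. The Vitali covering lemma and the regularity of $\nu$ give

$$\nu\{\theta^+>\tau\}\le C/\tau,\qquad \mu\{\theta^-<\tau\}\le C\tau.$$

The first is the maximal inequality. For the second, cover the set by balls with $\mu(B(x_i,r_i))<\tau r_i^s$ such that the balls $B(x_i,r_i/5)$ are disjoint; then $\sum r_i^s\le C$.

It follows that $\log_+(1/\theta^-)\in L^1(\mu)$ and $\sqrt{\theta^+}\in L^1(\nu)$. Young's inequality $Vy\le V\log V+e^y$, with $y=\frac12\log_+\theta^+$, gives $\log_+\theta^+\in L^1(\mu)$. By (1), $\|\mu\|_*<\infty$.

Next we show that

$$E_n(V\nu)=\frac Ms\log n+O(1).\tag{13}$$

For the lower bound, partition $\operatorname{supp}\nu$ into $n$ sets of diameter at most $Cn^{-1/s}$. For the upper bound, complete $A_1,\dots,A_n$ to a partition by adding one set. Since $\nu(A)\le C(\operatorname{diam}A)^s$, Jensen's inequality gives

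$$\begin{aligned}s\sum_i\mu(A_i)\log\frac D{\operatorname{diam}A_i}&\le\sum_i\mu(A_i)\log\frac{\mu(A_i)}{\nu(A_i)}+\sum_i\mu(A_i)\log\frac C{\mu(A_i)}\\&\le\int V\log V\,d\nu+M\log\frac{C(n+1)}M.\end{aligned}$$

This proves (13).

Finally, $T$ has the same nonzero eigenvalues as $P_\mu$ for $P=\mathfrak A\mathfrak A^*$, whose principal symbol is $|a|^2$. Apply part (a), and then (13) with $c_PV$ in place of $V$:

$$S_n(T)=\frac{\log n}s\int c_PV\,d\nu+O(1).$$

The trace formula follows from (F4). ∎
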